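\documentclass[a4paper,10pt,twoside]{article}

\usepackage{fullpage,amsmath,amssymb,amsthm}

\newtheorem{definition}{Definition}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{deflemma}[definition]{Definition-Lemma}
\newtheorem{question}[definition]{Question}

\newcommand{\dC}{{\mathbb C}}
\newcommand{\dH}{{\mathbb H}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\wH}{\widetilde{H}}
\newcommand{\blin}{b_h^{\mathrm{lin}}}
\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\DR}{DR}
\DeclareMathOperator{\Gl}{Gl}
\DeclareMathOperator{\Lie}{Lie}
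\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title{Bernstein polynomials and Brieskorn lattices\\ for arbitrary hypersurface singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We attach a Brieskorn lattice to every polynomial and to every germ of a holomorphic function, and prove that the Bernstein polynomial is the minimal polynomial of the residue on its saturation. This extends theorems of Malgrange and Sevenheck to arbitrary singularities. The lattice is built from an auxiliary generic quadratic function. For a linear free divisor, a generic linear form can be used instead if and only if the divisor is reductive.
\end{abstract}

\section{Introduction}

This paper expresses the Bernstein polynomial $b_h$ of an arbitrary function $h$ as the minimal polynomial of a residue endomorphism. It starts from two known formulas. For an isolated singularity, Malgrange \cite{Mal1} obtained $b_h(s)/(s+1)$ from the saturated Brieskorn lattice in the cohomology of the Milnor fibres. For the equation $h$ of a reductive linear free divisor, Sevenheck \cite[theorem 13]{Sev1} obtained $b_h$ from a logarithmic lattice in the Gau\ss-Manin system of a generic linear form $f$ on the fibres $h^{-1}(t)$.

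We show that Sevenheck's formula holds for \emph{every polynomial} $h$, once $f$ is given a generic quadratic part and the lattice is saturated (theorem \ref{theo:global}). For homogeneous $h$, and so for all linear free divisors, no saturation is needed. We then prove a local version for \emph{every holomorphic germ} $h$ on $(\dC^n,0)$ (theorem \ref{theo:local}). Let $F_t$ be the Milnor fibre and let $Y$ be a small non-zero level of a generic quadratic form. The forms $\omega/dh$, with $\omega$ a holomorphic $n$-form, define a lattice $H''$ in the bundle of relative cohomology groups $H^{n-1}(F_t,F_t\cap Y)$. If $\wH''$ is its saturation, then
$$
b_{h,0}(s)=\textup{minimal polynomial of }-\partial_t t\textup{ on }\wH''/t\wH''.
$$
This gives all roots of the local Bernstein polynomial $b_{h,0}$ with their multiplicities.

The quadratic part cannot be dropped. A generic linear form always yields a divisor of $b_h$. For a linear free divisor we prove that it yields $b_h$ \emph{only if} the divisor is reductive (corollary \ref{cor:LFD}), so the hypothesis of \cite{Sev1} is optimal for linear forms. We deduce this from an exact criterion for non-degenerate semi-invariants of prehomogeneous vector spaces. We also show that linear forms suffice for all essential hyperplane arrangements.

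The Gau\ss-Manin systems of \cite{Sev1} come from \cite{dGMS}. They were studied further in \cite{Sev2} and \cite{NS}, again for reductive linear free divisors. For general germs, the closest result we know is due to M.~Saito \cite[theorem 2]{Sai}, who uses the saturated Brieskorn lattice in $H^{n-1}(F_t)$. This lattice detects whether $-\alpha$ is a root, provided that none of $-\alpha,-\alpha-1,\ldots$ is a root at nearby points. It gives the multiplicity, provided that $e^{-2\pi i\alpha}$ is not a monodromy eigenvalue at nearby points. Absolute cohomology cannot do without some such restriction, since $H^{n-1}(F_t)=0$ when $h$ is independent of one of the variables.

Following Malgrange, we apply a de Rham functor to $\cD[s]h^s/\cD[s]h^{s+1}$. The point is to choose one which is exact and faithful. Both functors that we use are known. The global one rests on an observation of Bernstein on holonomic modules (see \cite{AGM}), and the local one on the index theorem for vanishing cycles (\cite{Gin}, \cite{Sab}). What we add is the identification of their values with lattices of differential forms.

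\section{Gau\ss-Manin systems and Brieskorn lattices}

This section defines the global and the local lattice and establishes their first properties. Throughout, $V=\dC^n$ with $n\geq 2$, $D=h^{-1}(0)$, and $A=\dC[x]\langle\partial_1,\ldots,\partial_n\rangle$ is the Weyl algebra.

Let $h\in\dC[x]$ be non-constant. On the $A[s]$-module $\cB=\dC[x,h^{-1},s]h^s$, put $t(g(s)h^s)=g(s+1)h^{s+1}$ and $\partial_t=-st^{-1}$. Thus $t$ is $A$-linear and bijective, and $s=-\partial_tt$. We write
$$
M=A[s]h^s,\qquad N=M/tM .
$$
For a holomorphic function $h$ on a manifold $X$, the analogous sheaves are $\cM=\cD_X[s]h^s$ and $\cN=\cM/t\cM$. Here $\cM$ is a submodule of the graph module $\cO_X[\partial_t]\delta$, with $h^s$ corresponding to $\delta=\delta(t-h)$. Let $W\subset T^*X$ be the closure of $\{(x,\lambda\, dh(x))\,|\,h(x)\neq0,\ \lambda\in\dC\}$, and let $W_0=W\cap\{h=0\}$, a set of dimension $n$.

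\begin{theorem}[\cite{Ka1}]\label{theo:Kashiwara}
The module $\cN$ is holonomic, its characteristic variety $\Ch(\cN)$ lies in $W_0$, and the eigenvalues of $s$ on it are negative rational numbers. If $h$ has no critical points outside $D$, then $\cM$ is $\cD_X$-coherent and $\Ch(\cM)=W$.
\end{theorem}

In particular $N$ is a holonomic $A$-module. The last assertion applies to germs and to homogeneous polynomials.

For $f\in\dC[x]$, the operators $\nabla_i=\partial_i-\partial f/\partial x_i$ commute. For an $A$-module $P$, let $\Phi_f^k(P)$, $-n\leq k\leq0$, be the cohomology of their Koszul complex, that is, of the de Rham complex with differential $d-df\wedge$. We abbreviate $\Phi_f(P)=\Phi^0_f(P)=P/\sum_i\nabla_iP$.

\begin{definition}
The Gau\ss-Manin system of $(f,h)$ is the $\dC[t,t^{-1}]\langle\partial_t\rangle$-module $G_f=\Phi_f(\cB)$. Its Brieskorn lattice $H_f$ is the $\dC[t]$-module of the classes $[g]$ of $gh^s$, for $g\in\dC[x]$. The saturation is $\wH_f=\dC[s]H_f$. We denote by $b_{h,f}$ the minimal polynomial of $s=-\partial_tt$ on $\wH_f/t\wH_f$.
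\end{definition}

The class $[g]$ represents the relative form $g\vol/dh$. For a reductive linear free divisor and a generic linear form $f$, the module $G_f$ is the system $G_1(*D)$ of \cite[lemma 7]{Sev1}. The lattice $H_f$ is then $G_1(\log D)$, because $\vol/dh$ generates the relative logarithmic forms of top degree.

\begin{lemma}\label{lem:compare}
\begin{enumerate}
\item $\wH_f$ is the image of $\Phi_f(M)\to G_f$.
\item If $\Phi_f^{-1}(N)=0$, then $\wH_f\cong\Phi_f(M)$ and $\wH_f/t\wH_f\cong\Phi_f(N)$.
\item If $h$ is homogeneous, then $\wH_f=H_f$.
\end{enumerate}
\end{lemma}
\begin{proof}
\begin{enumerate}
\item We have $A=\dC[\nabla]\cdot\dC[x]$, hence $M=\dC[\nabla]\cdot\dC[x,s]h^s$.
\item The module $\cB$ is the union of the $t^{-k}M$, and each $t^{-k-1}M/t^{-k}M$ is isomorphic to $N$ over $A$. So all the maps $\Phi_f(t^{-k}M)\to\Phi_f(t^{-k-1}M)$ are injective, and therefore so is $\Phi_f(M)\to G_f$. The second isomorphism follows by right exactness.
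\item Let $E=\sum x_i\partial_i$ and $d=\deg h$. The vanishing of the class of $\sum_i\nabla_i(x_igh^s)$ reads $d\cdot s[g]=[E(f)g-E(g)-ng]$.\qedhere
\end{enumerate}
\end{proof}

The genericity condition for quadratic forms comes from the next lemma (compare \cite[section 3]{AGM}).

\begin{lemma}\label{lem:generic}
Let $C\subset V\times V^*$ be a closed algebraic cone of dimension at most $n$. For $q$ in a dense Zariski open set of quadratic forms, the graph of $dq$ meets $C$ at most in the origin.
\end{lemma}
\begin{proof}
Fix $[x:\xi]\in\mathbb{P}(C)$. The set of $q$ with $dq(x)=\xi$ is empty if $x=0$, and has codimension $n$ otherwise. As $\mathbb{P}(C)$ is projective of dimension at most $n-1$, the union of these sets is a proper closed subset.
\end{proof}

We turn to the local situation. Let $0\neq h\in\dC\{x\}$ with $h(0)=0$, defined on a small ball $X$. Choose a Whitney stratification of $X$, with $D$ a union of strata, which satisfies Thom's condition $a_h$ (see \cite{Hir}). The union $\Lambda$ of the conormal bundles of the strata is a closed analytic set of dimension $n$, and $a_h$ says that $W_0\subset\Lambda$.

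Call a germ $f$ \emph{admissible} if $f(0)=0$, $df(0)=0$, and $(0,0)$ is an isolated point of the intersection of $\Lambda$ with the graph of $df$. Generic quadratic forms are admissible: apply lemma \ref{lem:generic} to the tangent cone of $\Lambda$ at $(0,0)$.

Fix an admissible $f$, a closed ball $B$ of radius $\varepsilon$ about $0$, and $Y=f^{-1}(\eta)$, where $0<|\eta|\ll\varepsilon\ll1$. Near $B$, the hypersurface $Y$ is smooth and transversal to the strata. The sphere $\partial B$ is transversal to the strata and to their intersections with $Y$. Put
$$
K=B\cap D,\qquad F_t=B\cap h^{-1}(t)\quad(0<|t|\ll|\eta|).
$$
By $a_h$, the fibre $h^{-1}(t)$ is transversal to $Y$, to $\partial B$ and to $Y\cap\partial B$. Hence the pairs $(F_t,F_t\cap Y)$ form a locally trivial family. Let $(\cH,\nabla)$ be the flat bundle with fibres $H^{n-1}(F_t,F_t\cap Y;\dC)$, and let $r$ be its rank.

Write $\Omega^n(K)$ for the holomorphic $n$-forms defined near $K$. For $\omega\in\Omega^n(K)$, the form $\omega/dh$ is closed on $F_t$ and vanishes on $F_t\cap Y$, for reasons of degree. It therefore defines a section $[\omega]$ of $\cH$ on a small punctured disc.

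\begin{deflemma}\label{lem:lattice}
The relative Brieskorn lattice of $h$ is $H''=\{[\omega]\,|\,\omega\in\Omega^n(K)\}$, and its saturation is $\wH''=\sum_{k\geq0}(t\nabla_t)^kH''$. Both are free $\dC\{t\}$-modules of rank $r$.
\end{deflemma}
\begin{proof}
Let $c(t)$ be a horizontal family of relative homology classes over a small sector. By Hardt's triviality theorem (see \cite{DM}), the sector splits into finitely many connected subanalytic pieces over which $(F_t,F_t\cap Y)$ is subanalytically trivial. Over each piece, $c(t)$ is thus represented by a subanalytic family of $(n-1)$-chains in $B$. The volumes in such a family are bounded (see \cite{YC}). By \L ojasiewicz's inequality, $|dh|\geq \mathrm{const}\cdot|h|$ near $K$. Hence
$$
\int_{c(t)}\omega/dh=O(|t|^{-1}).
$$
By Cauchy's estimates, this bound is preserved by $t\,d/dt$. So $\wH''$ lies in a fixed power of $t$ times a Deligne extension of $\cH$. In particular $H''$ and $\wH''$ are free of rank at most $r$.

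Now fix $t_0$. On the Stein compact set $F_{t_0}$, the relative cohomology is computed by the holomorphic forms whose pull-back to $Y$ vanishes. Moreover every holomorphic $(n-1)$-form on $F_{t_0}$ is $\omega/dh$ for some $\omega\in\Omega^n(B)$. Choose $\omega_1,\ldots,\omega_r\in\Omega^n(B)$ which give a basis of $\cH_{t_0}$. The sections $[\omega_i]$ are defined on the whole punctured disc and are independent at $t_0$. So they are independent over $\dC\{t\}$.
\end{proof}

\section{Bernstein Polynomials}

We now prove the two main theorems. Recall that the Bernstein polynomial $b_h$ of a polynomial $h$ is the monic generator of the ideal $\{b\in\dC[s]\,|\,b(s)h^s\in A[s]h^{s+1}\}$. It is the minimal polynomial of $s$ on $N$. For a germ, $b_{h,0}$ is the minimal polynomial of $s$ on the stalk $\cN_0$.

Besides the order filtration, $A$ carries the Bernstein filtration, by total degree in $x$ and $\partial$, and the filtration by the degree in $x$. The latter is the order filtration after Fourier transformation.

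\begin{lemma}\label{lem:symbols}
Let $I\subset A$ be a left ideal which is homogeneous for the grading $\deg x_i=1$, $\deg\partial_i=-1$. Then the three filtrations give the same ideal of symbols. In particular, the support of $A/I$ as a module over $\dC[\partial]=\dC[V^*]$ is the projection of $\Ch(A/I)$ to $V^*$.
\end{lemma}
\begin{proof}
In each case the ideal of symbols is spanned by the symbols of homogeneous elements of $I$. The three symbols of a homogeneous operator coincide.
\end{proof}

If $h$ is homogeneous of degree $d$, then $Eh^s=d\cdot s\,h^s$. So $M=Ah^s$, and the lemma applies to $M$.

\begin{theorem}\label{theo:global}
Let $h\in\dC[x]$ be any non-constant polynomial. There is a dense Zariski open set of quadratic forms $q$ such that, for every linear form $\ell$ and $f=q+\ell$, the space $\wH_f/t\wH_f$ is finite-dimensional and
$$
b_{h,f}(s)=b_h(s).
$$
If $h$ is homogeneous, then moreover $H_f=\wH_f$ is a free $\dC[t]$-module of finite rank, on which the connection has a logarithmic pole at $t=0$.
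\end{theorem}
\begin{proof}
Give $N$ a good filtration for the Bernstein filtration of $A$. Since $N$ is holonomic, the support $C$ of $\gr N$ is a cone of dimension $n$. Choose $q$ for $C$ as in lemma \ref{lem:generic}. The symbols $\sigma_i=\xi_i-\partial q/\partial x_i$ of the $\nabla_i$ have only the origin as a common zero on $C$. By the graded Nakayama lemma, $\gr N$ is finite over $\dC[\sigma_1,\ldots,\sigma_n]$. Hence $N$ is finite over $\dC[\nabla_1,\ldots,\nabla_n]$.

Since $[-x_i,\nabla_j]=\delta_{ij}$, the operators $-x_i$ define a flat connection on this coherent module. So $N$ is a vector bundle on $\mathrm{Spec}\,\dC[\nabla]$. It follows that $\Phi_f^k(N)=0$ for $k\neq0$, and that $\Phi_f(N)$ is the fibre at the origin. By lemma \ref{lem:compare}, this fibre is $\wH_f/t\wH_f$. For $p\in\dC[s]$, the endomorphism $p(s)$ of $N$ is horizontal. It therefore vanishes on one fibre if and only if it vanishes identically. This proves that $b_{h,f}=b_h$.

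Let $h$ be homogeneous. Then $W_0$ is a cone, and we choose $q$ for $C\cup W_0$. Give $M=Ah^s$ the Bernstein filtration. By theorem \ref{theo:Kashiwara} and lemma \ref{lem:symbols}, $\gr M$ is supported on $W$. The functions $\sigma_1,\ldots,\sigma_n,h$ have only the origin as a common zero on $W$, so $\gr M$ is finite over $\dC[\sigma,h]$. As $t(Ph^s)=Ph\cdot h^s$ for $P\in A$, the operator $t$ induces multiplication by $h$ on $\gr M$. Thus $M$ is finite over $\dC[\nabla,t]$, and $H_f=\wH_f$ is finite over $\dC[t]$. Its torsion submodule is stable under $t\partial_t$, hence supported at $t=0$. It is zero because $t$ is injective on $G_f$.
\end{proof}

\begin{theorem}\label{theo:local}
Let $h:(\dC^n,0)\to(\dC,0)$ be any non-zero holomorphic germ. Let $f$ be admissible, for instance a generic quadratic form. Then $b_{h,0}(s)$ is the minimal polynomial of $-\nabla_tt$ on the $r$-dimensional space $\wH''/t\wH''$.
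\end{theorem}

The proof needs three lemmas. We work on a neighbourhood of $B$. Let $\Omega^\bullet_{X,Y}$ be the complex of holomorphic forms whose pull-back to $Y$ is zero. Its terms are locally free, and $\Omega^n_{X,Y}=\Omega^n_X$. Let $\cD_X(-\log Y)$ be the subring of $\cD_X$ generated by $\cO_X$ and the vector fields tangent to $Y$. For a module $\cE$ over this ring, put
$$
C^\bullet(\cE)=\Gamma\bigl(K,\Omega^{n+\bullet}_{X,Y}\otimes_{\cO_X}\cE\bigr),\qquad \Psi(\cE)=H^0C^\bullet(\cE).
$$
All modules below are increasing unions of coherent $\cO_X$-modules, and $K$ is a Stein compact set. By Cartan's theorem B, the terms of these complexes of sheaves are acyclic on $K$, and $C^\bullet$ is an exact functor. We write $\DR\cE=\Omega_X^{n+\bullet}\otimes\cE$.

\begin{lemma}\label{lem:faithful}
Let $\cE$ be a holonomic $\cD_X$-module with a good filtration and with $\Ch(\cE)\subset W_0$. Then $C^\bullet(\cE)$ has cohomology only in degree $0$. The space $\Psi(\cE)=\dH^0(K,K\cap Y;\DR\cE)$ is finite-dimensional, and it vanishes if and only if $\cE_0=0$.
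\end{lemma}
\begin{proof}
The hypersurface $Y$ is non-characteristic for $\cE$. So its equation acts injectively on $\cE$, and the sequence
$$
0\longrightarrow\Omega^\bullet_{X,Y}\otimes\cE\longrightarrow\Omega^\bullet_X\otimes\cE\longrightarrow\Omega^\bullet_Y\otimes\cE\longrightarrow0
$$
is exact. By the Cauchy--Kovalevskaya--Kashiwara theorem (see \cite[section 4.3]{HTT}), the last map is a quasi-isomorphism along $Y$. Since $\cE$ is supported on $D$, the complex $C^\bullet(\cE)$ thus computes
$$
R\Gamma(K,K\cap Y;\DR\cE)=R\Gamma(B,B\cap Y;\DR\cE).
$$

The perverse sheaf $\DR\cE$ is constructible for our stratification. So the right-hand side is the stalk at $0$ of the vanishing cycle complex $\phi_f(\DR\cE)[-1]$. This complex is perverse, and it is supported at $0$ because $f$ is admissible (see \cite{KS}). It is therefore concentrated in degree $0$. By the index theorem (\cite{Gin}, \cite{Sab}), its dimension is the intersection number at $(0,0)$ of the characteristic cycle of $\cE$ with the graph of $df$. This intersection is proper, so the number is positive exactly when $(0,0)\in\Ch(\cE)$. That is the case exactly when $\cE_0\neq0$.
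\end{proof}

\begin{lemma}\label{lem:dimension}
We have $\dim\Psi(\cN)=r$.
\end{lemma}
\begin{proof}
Let $\cV=V^{>0}$ be the step of the Kashiwara--Malgrange filtration of $\cO_X[\partial_t]\delta$. We use the following facts (\cite{Ka2}, \cite{Mal2}, see also \cite[3.1]{Sai}). There is a $k$ with $t^k\cV\subset\cM\subset\cV$. The quotient $\cV/t\cV$ has a finite filtration such that $\DR$ of the associated graded module is the nearby cycle sheaf $\psi_h\dC_X[n-1]$.

The operator $t$ is injective and $\cD_X$-linear. Hence $\cV/\cM$ and $\cV/t\cV$ are isomorphic to coherent subquotients of $\cM/t^{k+1}\cM$, and lemma \ref{lem:faithful} applies to them. Compare the chains $t\cM\subset\cM\subset\cV$ and $t\cM\subset t\cV\subset\cV$. As $\cV/\cM\cong t\cV/t\cM$, the exactness of $\Psi$ gives
$$
\dim\Psi(\cN)=\dim\Psi(\cV/t\cV)=\dim\dH^{n-1}(K,K\cap Y;\psi_h\dC_X).
$$
By the transversality of $Y$ and $\partial B$ to the strata and by Thom's isotopy lemmas, $\psi_h$ commutes with restriction to $B$ and to $B\cap Y$. Since $h$ is proper on these sets, the last group is $H^{n-1}(F_t,F_t\cap Y;\dC)$.
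\end{proof}

\begin{lemma}\label{lem:generation}
The classes of $\omega\otimes h^s$, for $\omega\in\Omega^n(K)$, generate $\Psi(\cM)$ over $\dC[s]$.
\end{lemma}
\begin{proof}
Put $U_0=\cD_X(-\log Y)[s]h^s$. We first show that $\Omega^\bullet_{X,Y}\otimes(\cM/U_0)$ is exact along $K$. Outside $Y$ it is zero. At a point of $K\cap Y$, take coordinates $y=f-\eta,z_2,\ldots,z_n$. Then the complex is the Koszul complex of $\partial_yy,\partial_{z_2},\ldots,\partial_{z_n}$ on $\cM/U_0$. It suffices to show that $\partial_yy$ is bijective on this module.

At our point, the covector $dy$ is not in $\Lambda$, hence not in $W=\Ch(\cM)$. So $h^s$ is annihilated by an operator
$$
P=\partial_y^m+\sum_{j<m}P_j(y,z,\partial_z)\,\partial_y^j .
$$
The modules $U_k=\sum_{j\leq k}\cD_X(-\log Y)[s]\partial_y^jh^s$ exhaust $\cM$. For $k\geq m$, the relation $\partial_y^{k-m}Ph^s=0$ gives $U_k=U_{k-1}$. For $1\leq k<m$, the relation $y^{m-k}Ph^s=0$ gives
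$$
\prod_{i=1}^{m-k}(\partial_yy-i)\cdot\partial_y^kh^s=y^{m-k}\partial_y^mh^s\in U_{k-1}.
$$
On $U_k/U_{k-1}$, the operator $\partial_yy$ commutes with $\cD_X(-\log Y)[s]$, and $\partial_y^kh^s$ is a generator. So $\partial_yy$ is annihilated there by a polynomial with non-zero roots, and is bijective. It is then bijective on $\cM/U_0$.

Consequently $\Psi(U_0)=\Psi(\cM)$. By Cartan's theorems A and B, a section of $U_0$ over $K$ is a finite sum of terms $s^j\vartheta_1\cdots\vartheta_kgh^s$, with $g\in\cO(K)$ and with vector fields $\vartheta_i$ tangent to $Y$. For such a field $\vartheta$ and a section $v$ of $U_0$, we have $\iota_\vartheta\omega\in\Omega^{n-1}_{X,Y}$ and
$$
d(\iota_\vartheta\omega\otimes v)=\Lie_\vartheta\omega\otimes v+\omega\otimes\vartheta v .
$$
Using this formula we remove the $\vartheta_i$ one at a time.
\end{proof}

\begin{proof}[Proof of theorem \ref{theo:local}]
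For $p\in\dC[s]$, lemma \ref{lem:faithful} gives $p(s)\Psi(\cN)=\Psi(p(s)\cN)$, and this space vanishes if and only if $p(s)\cN_0=0$. Hence $b_{h,0}$ is the minimal polynomial of $s$ on $\Psi(\cN)$. It remains to identify $\Psi(\cN)$ with $\wH''/t\wH''$.

Define a map $\pi$ from $\Gamma(K,\Omega_X^n\otimes\cO_X[\partial_t]\delta)$ to sections of $\cH$ by
$$
\pi(\omega\otimes\partial_t^k\delta)=\nabla_t^k[\omega].
$$
It commutes with $t$, and it transforms $\partial_t$ into $\nabla_t$. Let $\beta\in\Omega^{n-1}_{X,Y}(K)$. For a horizontal family of relative cycles, Stokes' formula gives $\frac{d}{dt}\int_{c(t)}\beta=\int_{c(t)}d\beta/dh$. There is no boundary term, because the boundaries move inside $Y$ and $\beta$ vanishes on $Y$. Thus $\nabla_t[dh\wedge\beta]=[d\beta]$, and $\pi$ annihilates
$$
d(\beta\otimes\partial_t^k\delta)=d\beta\otimes\partial_t^k\delta-(dh\wedge\beta)\otimes\partial_t^{k+1}\delta .
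$$
So $\pi$ induces a map on $\Psi(\cM)$. By lemma \ref{lem:generation}, its image is $\wH''$. We obtain a surjection
$$
\Psi(\cN)=\Psi(\cM)/t\Psi(\cM)\longrightarrow\wH''/t\wH''
$$
which transforms $s$ into $-\nabla_tt$. Both sides have dimension $r$, by lemma \ref{lem:dimension} and definition-lemma \ref{lem:lattice}. So it is an isomorphism.
\end{proof}

\section{Consequences and Examples}

We return to polynomials and ask when the quadratic part of $f$ can be omitted. We regard $A$ as the ring of differential operators on $V^*$, with coordinates $y_i=\partial_i$ and derivations $\partial_{y_i}=-x_i$. For a linear form $f$, the $\Phi_f^k$ then compute the derived fibre at the point $f\in V^*$. A homogeneous polynomial $h$ is called \emph{non-degenerate} if $\varphi=d\log h:V\setminus D\to V^*$ is dominant.

\begin{deflemma}\label{lem:linear}
Call $f\in V^*$ generic if $N$ is a vector bundle on $V^*$ near $f$. For all such $f$, the polynomial $b_{h,f}$ equals the minimal polynomial $\blin$ of $s$ on $N\otimes_{\dC[V^*]}\dC(V^*)$. It divides $b_h$. If $h$ is homogeneous and degenerate, then $\blin=1$.
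\end{deflemma}
\begin{proof}
Since $N$ is holonomic, the generic forms fill a dense open set. For them $\wH_f/t\wH_f$ is the fibre of $N$ by lemma \ref{lem:compare}, and $s$ is horizontal. This gives the first two claims. If $h$ is degenerate, then $W$ does not dominate $V^*$. By lemma \ref{lem:symbols}, $M$ is then a torsion module over $\dC[V^*]$, and so is $N$.
\end{proof}

Let $G\subset\Gl(V)$ be a connected algebraic group with an open orbit $U$ and Lie algebra $\fg$. Let $h$ be a non-degenerate homogeneous semi-invariant polynomial. We write $\chi$ for its character and also for the differential of this character.

We recall some facts from Sato's theory (see \cite{SK}). The map $\varphi$ is equivariant and dominant, so $U^*=\varphi(U)$ is an open orbit in $V^*$. A point $x\in U$ with $\varphi(x)=y$ satisfies $\langle y,\gamma x\rangle=\chi(\gamma)$ for all $\gamma\in\fg$. These equations determine $x$, because $\fg y=V^*$. Hence $\varphi:U\to U^*$ is an isomorphism. The rational functions
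$$
h^*=1/(h\circ\varphi^{-1}),\qquad J=\det(\partial_i\partial_j\log h)\circ\varphi^{-1}
$$
on $V^*$ are semi-invariants with characters $\chi^{-1}$ and $\det^{-2}$. For reductive $G$, the functional equation in the following proof is the classical one of Sato, and its minimality is due to Gyoja \cite{Gyo}.

\begin{theorem}\label{theo:PV}
In this situation, let $d=\deg h$. Every $f\in U^*$ is generic, the lattice $H_f$ is free of rank $d$ over $\dC[t]$, and $\deg\blin=d$. We have $\blin=b_h$ if and only if $h^*$ is a polynomial.
\end{theorem}
\begin{proof}
We first note that $\cB$ is torsion free over $\dC[\partial,s]$. Indeed, let $0\neq p\in\dC[\partial,s]$ have top homogeneous part $p_0$. Applying $p$ to $g(s)h^s$ multiplies the leading coefficient of $g$ with respect to $s$ by $p_0(\varphi(x),1)$. This is non-zero because $\varphi$ is dominant.

Put $u=h^s$. For $\gamma\in\fg$, let $\delta_\gamma=\sum\gamma_{ij}x_j\partial_i$ and $\delta_\gamma^*=-\sum\gamma_{ij}y_i\partial_{y_j}$ be the induced vector fields on $V$ and $V^*$. In $A$ we have $\delta_\gamma^*=\delta_\gamma+\tr\gamma$. Hence
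\begin{equation}\label{eq:invariance}
\delta_\gamma^*u=(s\chi(\gamma)+\tr\gamma)u .
\end{equation}
Let $R$ be the local ring of $V^*$ at $f\in U^*$. The $\delta^*_\gamma$ generate all vector fields at $f$, so $R\otimes M=R[s]u$, and this module is free over $R[s]$. Write $tu=\beta u$ with $\beta\in R[s]$. Applying $t$ to \eqref{eq:invariance} gives $\delta_\gamma^*\beta=\chi(\gamma)\beta$. So $\beta h^*$ is invariant, and
\begin{equation}\label{eq:Sato}
h^*\cdot tu=b(s)\,u\quad\textup{for some }b\in\dC[s].
\end{equation}
If $h^*=p_1/p_2$ with homogeneous polynomials $p_i$, this says that $p_1(\partial)h^{s+1}=b(s)p_2(\partial)h^s$. Now $\deg p_1-\deg p_2=d$ and $p_1(\varphi)h=p_2(\varphi)$. Comparing leading terms in $s$ shows that $b$ is monic of degree $d$.

It follows that $R\otimes N=R[s]/(b)$. Thus $f$ is generic and $\blin=b$. Also $H_f=\dC[s]u$, where $t$ acts by $g(s)u\mapsto g(s+1)b(s)u/h^*(f)$. So $u,su,\ldots,s^{d-1}u$ is a basis over $\dC[t]$.

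If $h^*$ is a polynomial, then $h^*(\partial)h^{s+1}=b(s)h^s$. So $b_h$ divides $b$, and the two are equal.

Conversely, suppose that $b_h=b$, say $b(s)u=P(s)tu$ with $P\in A[s]$. Using \eqref{eq:Sato} and cancelling $b(s)$, we get $u=P(s)\bigl((h^*)^{-1}u\bigr)$ in $\dC(V^*)[s]u$. The equations \eqref{eq:invariance} determine the connection on this module, and they are also satisfied by $J^{-1/2}(h^*)^{-s}$. So for every $s_0\in\dC$ we have the identity of multivalued functions
$$
J^{-1/2}(h^*)^{-s_0}=P(s_0)\bigl(J^{-1/2}(h^*)^{-s_0-1}\bigr).
$$
Assume that $h^*$ has a pole of order $m\geq1$ along a prime divisor $Z$, and let $j$ be the order of $J$ along $Z$. Choose $s_0$ with $m(s_0+1)=j/2$. Near a general point of $Z$, the right-hand side is then holomorphic, while the left-hand side has a pole of order $m$. This contradiction shows that $h^*$ is a polynomial.
\end{proof}

Now let $D$ be a linear free divisor with reduced equation $h$, and let $G$ be the identity component of its linear symmetry group. Recall from \cite{GMNS} that $\dim G=n$, that $U=V\setminus D$ is an orbit with finite isotropy groups, and that $h(x)=\det(\gamma_1x,\ldots,\gamma_nx)$ for a basis $(\gamma_i)$ of $\fg$. The divisor is called \emph{reductive} if $G$ is reductive, and \emph{special} if $\chi=\det$.

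\begin{corollary}\label{cor:LFD}
For a linear free divisor $D$, the following are equivalent.
\begin{enumerate}
\item $D$ is reductive.
\item $\blin=b_h$.
\item $h$ is non-degenerate and $\deg b_h=n$.
\item $h$ is non-degenerate and $D$ is special.
\end{enumerate}
\end{corollary}
\begin{proof}
By definition-lemma \ref{lem:linear} and theorem \ref{theo:PV}, each of 2.\ and 3.\ is equivalent to the condition
$$
(*)\qquad h\textup{ is non-degenerate and }h^*\textup{ is a polynomial.}
$$
That 1.\ implies 4.\ is known, see \cite[section 2]{dGMS} and \cite[sections 1 and 2]{GS}.

Assume 4. The polynomial $h^\vee(y)=\det(\gamma_1y,\ldots,\gamma_ny)$ is non-zero, since $V^*$ has an open orbit. The characters of $h$ and $h^\vee$ are $\det\cdot(\det\Ad)^{-1}$ and $\det^{-1}\cdot(\det\Ad)^{-1}$. As $D$ is special, $\det\Ad=1$, so $h^\vee$ has character $\chi^{-1}$. Thus $h^*$ is a constant multiple of $h^\vee$, and $(*)$ holds.

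Assume $(*)$. We construct an invariant integral on $G$. For $p\in\dC[V^*]$ and $g\in\dC[V]$, put $\langle p,g\rangle=(p(\partial)g)(0)$. Then $\langle (h^*)^k,h^k\rangle=b_h(0)\cdots b_h(k-1)$, which is non-zero by theorem \ref{theo:Kashiwara}. So
$$
\rho_k(g/h^k)=\langle (h^*)^k,g\rangle\big/\langle (h^*)^k,h^k\rangle
$$
is a $G$-invariant linear form on $h^{-k}\dC[V]$ with $\rho_k(1)=1$. The semi-invariant $h(\partial_y)(h^*)^{k+1}$ has the same character as $(h^*)^k$, so it equals $c_k(h^*)^k$ for a constant $c_k$. Hence $\langle (h^*)^{k+1},hg\rangle=c_k\langle (h^*)^k,g\rangle$. The restriction of $\rho_{k+1}$ is therefore a multiple of $\rho_k$, and evaluation at $1$ shows that they agree.

We obtain an invariant linear form on $\dC[U]$. Averaging over a finite isotropy group gives a left invariant linear form $\rho$ on $\dC[G]$ with $\rho(1)=1$. For every rational representation of $G$, the map $v\mapsto\rho(g\mapsto gv)$ is a functorial projection onto the invariants. Taking invariants is thus an exact functor, and $G$ is reductive.
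\end{proof}

\textbf{Remark:} That 1.\ implies 2.\ is Sevenheck's theorem. It is stated in \cite{Sev1} in terms of $t\partial_t=-s-1$, and the two formulations agree by the symmetry $b_h(-s-2)=\pm b_h(s)$ of \cite{GS}. It is asked in \cite[section 2.1]{dGMS} whether special linear free divisors are reductive. The corollary gives a positive answer for non-degenerate $h$.

\medskip

Linear forms also suffice for a large class of divisors which in general are neither free nor prehomogeneous.

\begin{proposition}
Let $h$ be a product of linear forms which span $V^*$, repetitions being allowed. Then $\blin=b_h$.
\end{proposition}
\begin{proof}
The module $\blin(s)N$ is a quotient of $N$, and it is a torsion module over $\dC[\partial]$. Suppose that it is non-zero, and let $N'$ be a simple $A[s]$-module quotient of it. On $N'$, the operator $s$ acts by a scalar $-\alpha$ with $\alpha>0$. So $N'=Au$ is a simple $A$-module, where $u$ is the image of $h^s$. The annihilator of $u$ is homogeneous, since $u$ is an eigenvector of $E$.

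For $0\neq v\in V$, let $h_v$ be the product of those factors of $h$ which do not vanish at $v$. Its degree $e$ is positive. Since $h/h_v$ is constant in the direction $v$, we have
\begin{equation}\label{eq:arr}
\bigl(h_v\partial_v+\alpha\,\partial_v(h_v)\bigr)u=0 .
\end{equation}
Let $(x,\xi)\in\Ch(N')$, and let $L$ be the intersection of the hyperplanes of $D$ through $x$. For $0\neq v\in L$ we have $h_v(x)\neq0$, so \eqref{eq:arr} gives $\xi(v)=0$. Thus $\Ch(N')$ lies in a finite union of spaces $L\times L^\perp$. Its components have dimension $n$, so they are among these spaces.

By lemma \ref{lem:symbols}, the support of $N'$ in $V^*$ is the union of the corresponding $L^\perp$. All of these are proper subspaces, since $N'$ is a torsion module. Hence a product of operators $\partial_v$ with $v\neq0$ annihilates $u$, and one of them has non-zero kernel. By simplicity it is locally nilpotent on $N'$. Choose coordinates in which it is $\partial_1$. Then $N'=\dC[x_1]\otimes\ker\partial_1$. Write $u=\sum_{k\leq m}x_1^ku_k$ with $u_k\in\ker\partial_1$ and $u_m\neq0$. The coefficient of $x_1^e$ in $h_v$ is a non-zero constant. So the coefficient of $x_1^{m+e-1}$ in \eqref{eq:arr} gives $(m+\alpha e)u_m=0$, which is impossible. Hence $\blin(s)N=0$.
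\end{proof}

\textbf{Examples:} We compute $\blin$ for some non-reductive linear free divisors. Let $f\in U^*$, and let $I(s)=\int h^se^{-f}\vol$, taken over a chain on which one can integrate by parts for $\mathrm{Re}\,s\gg0$. Then \eqref{eq:Sato} gives $h^*(f)I(s+1)=\blin(s)I(s)$.

First let $h$ be the product of the leading principal minors of a symmetric $m\times m$ matrix (see \cite{GMNS}). It is non-degenerate, since $\log h$ is strictly concave on the cone of positive definite matrices. We have $\varphi(\mathrm{diag}(m,\ldots,2,1))=\tr$. Integrating over this cone with $f=\tr$ and using the Cholesky decomposition, one finds that $I(s)$ is a constant times $\prod_{j=1}^m\Gamma\bigl(js+\frac{j+1}{2}\bigr)$. Hence
$$
\blin(s)=\prod_{j=1}^m\prod_{k=0}^{j-1}\Bigl(s+\frac{j+1+2k}{2j}\Bigr).
$$
For $m\geq2$ this is a proper divisor of $b_h$, by corollary \ref{cor:LFD}.

Next let $h=x(y^3-3xyz+3x^2w)$ and $f=x+w=\varphi(3,0,0,1)$. The Hessian of $\log h$ at this point is invertible. Put $z'=z/x-y^2/(3x^2)$ and $v=w-yz'$. Then
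$$
h=3x^3v,\qquad f=x+v+yz',\qquad \vol=x\,dx\wedge dy\wedge dz'\wedge dv .
$$
Integration over $\{x>0,\ v>0,\ z'=\overline y\}$ gives a non-zero constant times $3^s\Gamma(3s+2)\Gamma(s+1)$.

Table \ref{tab:examples} compares these results with the Bernstein polynomials computed in \cite[table 1]{GS}. In the first case linear forms miss a multiplicity, and in the second they also miss four roots. By theorem \ref{theo:global}, a generic quadratic form recovers them all.

\begin{table}[h]
$$
\renewcommand{\arraystretch}{1.5}
\begin{array}{c|c|c}
h&\blin&b_h/\blin\\ \hline
x(xz-y^2)&(s+\frac34)(s+1)(s+\frac54)&s+1\\ \hline
x(y^3-3xyz+3x^2w)&(s+\frac23)(s+1)^2(s+\frac43)&(s+\frac35)(s+\frac45)(s+1)(s+\frac65)(s+\frac75)
\end{array}
$$
\caption{The part of the Bernstein polynomial detected by linear forms}
\label{tab:examples}
\end{table}

We end with a question that we have not settled. In theorem \ref{theo:PV} we have $h^*(dh)=h^{d-1}$. A homogeneous rational function of degree $d$ is a polynomial exactly when it is bounded by a multiple of $|y|^d$. So the criterion of that theorem is equivalent to an inequality $|dh|^d\geq c\,|h|^{d-1}$ with $c>0$, which makes sense without any group action.

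\begin{question}
Is $\blin=b_h$ for every non-degenerate homogeneous polynomial $h$ of degree $d$ which satisfies $|dh|^d\geq c\,|h|^{d-1}$ on $V$ for some $c>0$?
\end{question}

\end{document}
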